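\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\G{{\mathbb G}}
\def\g{{\mathfrak g}}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\spt{\operatorname{spt}}
\def\dist{\operatorname{dist}}
\def\Lip{\operatorname{Lip}}

\title[The maximal differentiability bundle]{The maximal differentiability bundle of a measure on a Carnot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the directions in which all real Lipschitz functions on a Carnot group are differentiable almost everywhere with respect to a given Radon measure. In Euclidean space, by a theorem of Alberti and Marchese, they form the decomposability bundle. We show that this is false in every non-abelian Carnot group, and we prove the statement that replaces it. The directions always form a bundle of homogeneous subgroups, and a single Lipschitz function has no derivative in any other direction. This bundle lies between the decomposability bundle and its normal closure, and both bounds are attained. We characterize it by a transport condition, and we compute it for doubling measures on homogeneous subgroups and for asymptotically doubling measures on the Heisenberg groups.
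\end{abstract}
\maketitle

\section{Introduction}

A Lipschitz function need not be differentiable almost everywhere with respect to a singular measure. It does keep a derivative in certain directions, which depend only on the measure. In this paper $\G$ is a Carnot group with dilations $\delta_t$, and $\mu$ is an arbitrary Radon measure on $\G$. We look for the elements $v\in\G$ for which the derivative
\begin{equation}\label{der}
\partial_vf(x)=\lim_{t\to0}\frac{f(x\,\delta_tv)-f(x)}{t},\qquad\text{where }\delta_{-t}v:=\delta_t(v^{-1}),
\end{equation}
exists $\mu$-almost everywhere for every Lipschitz function $f:\G\to\R$. We begin with what is known.

\medskip
$\bullet$ In $\R^n$ the problem was solved by Alberti and Marchese \cite{AM}. Their \emph{decomposability bundle} $V(\mu,x)$ is spanned by the tangents to the curves into which parts of $\mu$ can be decomposed. Every Lipschitz function is differentiable along $V(\mu,x)$ almost everywhere. Moreover the bundle is \emph{maximal}: some Lipschitz function has, almost everywhere, no derivative in any direction outside it. Together with \cite{DPR}, this gives the converse of Rademacher's theorem.

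\medskip
$\bullet$ A tangent space to a measure in $\R^n$ can also be defined by duality, through the weak* limits of gradients of functions that tend to zero \cite{BCJ,BBD}. Arroyo-Rabasa, Aussedat and Bouchitt\'e \cite{AAB} identified it with $V(\mu,x)$ and obtained from it a second proof of maximality.

\medskip
$\bullet$ On a Carnot group, the case of the Haar measure is Pansu's theorem \cite{Pansu}. Pinamonti and Speight \cite{PS} showed that horizontal derivatives combine into a differential outside a $\sigma$-porous set. Tangential differentiability on submanifolds of Heisenberg groups is proved in \cite{JNV}.

\medskip
$\bullet$ The closest result to ours is due to De Philippis, Marchese, Merlo, Pinamonti and Rindler \cite{DMMPR}. For every Radon measure on $\G$ they define $V(\mu,x)$ as the subgroup generated by the tangents to horizontal curves that decompose $\mu$. They prove that Lipschitz maps are differentiable along it, and they prove the converse of Pansu's theorem. Their theorem does not say whether $V(\mu,x)$ is maximal, and to our knowledge this half of the Alberti--Marchese theorem has remained open.

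\medskip
It turns out that $V(\mu,x)$ is not maximal. The next example, which is justified in Section \ref{s5}, shows why.

\begin{example}
Consider the first Heisenberg group with the horizontal fields $X=\partial_x$ and $Y=\partial_y+x\partial_z$. Let $\mu=dx\otimes\vartheta(dy)\otimes dz$, where $\vartheta$ is a singular doubling measure on $\R$. Then $V(\mu,\cdot)$ is the line spanned by $X$. At a typical point, every blow-up of a Lipschitz function is, up to a linear term, a Lipschitz function $g(y,z)$. Since $Yg=\partial_yg+x\partial_zg$ stays bounded as $x\to\infty$, we get $\partial_zg=0$. So every Lipschitz function also has a derivative in the vertical direction $\mu$-a.e. If $\vartheta$ is replaced by a Dirac mass, the bundle $V$ is the same, but the vertical derivative may fail to exist almost everywhere.
\end{example}

Thus the maximal bundle is not even determined by the decomposability bundle. In Theorem \ref{main} we prove that it nevertheless exists for every Radon measure on every Carnot group, and that it is a bundle $D(\mu,x)$ of homogeneous subgroups. In Theorem \ref{upper} we prove that
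$$V(\mu,x)\ \subset\ D(\mu,x)\ \subset\ \text{normal closure of }V(\mu,x).$$
In particular the maximality statement of \cite{AM} remains true for horizontal directions. Both bounds are attained, and $D=V$ holds for all measures only when $\G$ is abelian (Corollary \ref{sharp}).

The paper is organized as follows. Section \ref{s2} collects the tools. In Section \ref{s3} we construct $D$ and characterize it, for all measures, by a transport condition. Section \ref{s4} compares $D$ with $V$. In Section \ref{s5} we compute $D$ explicitly for doubling measures on homogeneous subgroups and for asymptotically doubling measures on the Heisenberg groups. We consider real-valued functions only; maps into non-abelian groups are not treated.

\section{Preliminary results on Carnot groups and measures}\label{s2}

\subsection{Difference quotients and gradients}

We identify $\G$ with its Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$ through the exponential map. We fix a scalar product on $\g_1$. We denote by $d$ the Carnot--Carath\'eodory distance, by $B(x,r)$ its closed balls, and we set $\|v\|=d(0,v)$. The projection $\pi:\G\to\g_1$ is a $1$-Lipschitz homomorphism. A \emph{homogeneous subgroup} is a closed subgroup invariant under dilations, that is, a graded subalgebra. The horizontal gradient $\nabla\varphi$ of a smooth function takes values in $\g_1$, and $\Lip\varphi=\|\nabla\varphi\|_\infty$.

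For $t>0$ we put $\Delta_tf(x,v)=\big(f(x\,\delta_tv)-f(x)\big)/t$ and
$$Mf(x,v)=\sup_{0<t\le1}|\Delta_tf(x,v)|,\qquad
\omega_f(x,v)=\limsup_{t\downarrow0}\Delta_tf(x,v)-\liminf_{t\downarrow0}\Delta_tf(x,v).$$
If $f$ is $1$-Lipschitz, these functions are Borel in $x$ and $2$-Lipschitz in $v$. We fix a countable dense set $\Gamma\subset\G$. An inequality between such functions that holds a.e.\ for each $v\in\Gamma$ then holds for a.e.\ $x$ and all $v$.

For smooth $\varphi$ we have $\Delta_t\varphi(x,v)\to\langle\nabla\varphi(x),\pi v\rangle$. For $\varphi\in C_c^\infty(\G)$, integration along a geodesic gives
\begin{equation}\label{taylor}
|\Delta_t\varphi(x,v)-\langle\nabla\varphi(x),\pi v\rangle|\le t\|v\|^2\Lip(\nabla\varphi).
\end{equation}

Multiplying $\mu$ by a positive continuous function changes neither its null sets, nor its density points, nor its tangent measures. In the proofs we may therefore assume that $\mu$ is a probability measure.

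Let $f$ be $1$-Lipschitz. The convolutions $x\mapsto\int k(y)f(y^{-1}x)\,dy$ with smooth probability densities $k$ are smooth and $1$-Lipschitz. They converge to $f$ locally uniformly when $\spt k$ shrinks to $0$. Their gradients are bounded in $L^2(\mu)$. By Mazur's lemma we thus find smooth $1$-Lipschitz functions $f_n$ and a Borel field $\xi:\G\to\g_1$ such that
\begin{equation}\label{approx}
|f_n-f|\le\frac1{2n}\ \text{ on }B(0,n+2),\qquad\nabla f_n\to\xi\quad\mu\text{-a.e.}
\end{equation}
We call any such $\xi$ a \emph{$\mu$-gradient} of $f$. If $f=\dist(\cdot,K)$ with $K$ compact, we may start from convolutions of $(f-1/n)_+$, and we obtain a $\mu$-gradient that vanishes on $K$.

\subsection{Tangential and normal fields}

A Lipschitz curve $\gamma:[0,1]\to\G$ has at a.e.\ $\tau$ a velocity $\gamma'(\tau)\in\g_1$, and $d\big(\gamma(\tau+h),\gamma(\tau)\delta_h\gamma'(\tau)\big)=o(h)$. To a finite measure $\Pi$ on the set of these curves we associate the measure
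$$\mu_\Pi(B)=\iint 1_B(\gamma(\tau))\,|\gamma'(\tau)|\,d\tau\,d\Pi(\gamma).$$

\begin{definition}[\cite{AM,DMMPR}]\label{dec}
We denote by $H(x)$ the $\mu$-a.e.\ smallest Borel family of linear subspaces of $\g_1$ with the following property. If $B$ is a Borel set and $1_B\,\mu_\Pi\ll\mu$, then $\gamma'(\tau)\in H(\gamma(\tau))$ for $\Pi\otimes d\tau$-a.e.\ $(\gamma,\tau)$ with $\gamma(\tau)\in B$. The decomposability bundle $V(\mu,x)$ is the subgroup generated by $H(x)$.
\end{definition}

In the quoted papers the condition is stated for curve fragments. The two forms are equivalent, since a fragment extends to a curve, and the part of a curve lying in $B$ is, up to a null set, a countable union of fragments.

We write $P_x$ for the orthogonal projection of $\g_1$ onto $H(x)$. For a $\g_1$-valued measure $S$ we define $\langle-\div S,\varphi\rangle=\int\langle\nabla\varphi,dS\rangle$. The next fact is standard (compare \cite{AM,DMMPR}).

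\begin{lemma}\label{smirnov}
If $S$ and $\div S$ are finite measures, then $\frac{dS}{d\mu}(x)\in H(x)$ for $\mu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
After multiplication by a cut-off function, $S$ has compact support. Identifying $\g_1$ with the horizontal left-invariant fields, we view $S$ as a Euclidean normal $1$-current. By Smirnov's theorem \cite{Sm}, it is the integral, with respect to a finite measure $\Pi$, of currents carried by Euclidean Lipschitz curves, and its mass is the integral of their lengths. Hence $\Pi$-a.e.\ curve is a.e.\ tangent to the direction $dS/d|S|$. These curves are therefore horizontal, and $\mu_\Pi$ has the same null sets as $|S|$. We conclude by applying Definition \ref{dec} to a set $B$ of full $\mu$-measure such that $1_B|S|\ll\mu$.
\end{proof}

Conversely, fields normal to $H$ are almost gradients of small functions. The proof adapts the duality argument of \cite[Lemma 4.1]{BBD}.

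\begin{lemma}\label{normal}
Let $\zeta:\G\to\g_1$ be Borel, with $|\zeta|\le1$ and $P_x\zeta(x)=0$ $\mu$-a.e. For every $\eps>0$ there is $\eta\in C_c^\infty(\G)$ such that $|\eta|\le\eps$, $|\nabla\eta|\le1$ and $\int|\nabla\eta-\zeta|\,d\mu\le\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the convex set of all $\eta\in C_c^\infty(\G)$ with $|\eta|\le\eps$ and $|\nabla\eta|\le1$. If $\zeta$ is not in the $L^1(\mu)$ closure of $\nabla\mathcal C$, there is $\sigma\in L^\infty(\mu;\g_1)$ such that
$$m:=\sup_{\eta\in\mathcal C}\int\langle\sigma,\nabla\eta\rangle\,d\mu<\int\langle\sigma,\zeta\rangle\,d\mu .$$
We apply the Hahn--Banach theorem to the pairs $(\eta/\eps,\nabla\eta)$ in $C_0(\G)\times C_0(\G;\g_1)$ with the maximum norm. It gives measures $\nu$ and $\lambda$ with $\eps\|\nu\|+\|\lambda\|=m$ and $-\div(\sigma\mu-\lambda)=\nu$. By Lemma \ref{smirnov}, $\sigma-d\lambda/d\mu$ lies in $H$ a.e. Therefore
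$$\int\langle\sigma,\zeta\rangle\,d\mu=\int\Big\langle\frac{d\lambda}{d\mu},\zeta\Big\rangle\,d\mu\le\|\lambda\|\le m,$$
which is a contradiction.
\end{proof}

\section{The differentiability bundle}\label{s3}

\subsection{Null sequences}

Gradients do not detect non-horizontal directions. We will detect them through the maximal quotients $M\varphi_n$ of the following sequences.

\begin{definition}
A sequence $\varphi_n\in C_c^\infty(\G)$ is a \emph{null sequence} if $|\nabla\varphi_n|\le1$, $\|\varphi_n\|_\infty\to0$ and $\int|\nabla\varphi_n|\,d\mu\to0$.
\end{definition}

As in the Euclidean constructions of \cite{AM,AAB}, non-differentiable functions are obtained by adding perturbations at widely separated scales.

\begin{lemma}\label{glue}
For each $i\ge1$ let $(\varphi^i_n)_n$ be a null sequence. There are indices $n_1<n_2<\dots$, a $1$-Lipschitz function $f$ and a Borel function $\theta>0$ such that, with $\psi_i=\varphi^i_{n_i}$,
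$$\omega_f(x,v)\ge\theta(x)\limsup_{i\to\infty}M\psi_i(x,v)\qquad\text{for $\mu$-a.e.\ $x$ and all $v\in\G$.}$$
\end{lemma}

\begin{proof}
Put $F_0=\psi_0=0$ and $\tau_0=1$. Suppose that $F_{i-1}\in C_c^\infty(\G)$ has been constructed, with $\rho_{i-1}:=1-|\nabla F_{i-1}|>0$ everywhere. The function $\theta_i=(1-|\nabla F_{i-1}|^2)/4$ is smooth, is constant outside a compact set, and satisfies $0<\theta_i\le\rho_{i-1}/2$. We first choose $0<\tau_i\le\tau_{i-1}/2$ with
$$\tau_i\big(\Lip(\nabla F_{i-1})+\Lip(\nabla\psi_{i-1})\big)\le2^{-i}.$$
We then choose $n_i$ so large that
$$\int|\nabla\psi_i|\,d\mu\le2^{-i},\qquad\|\psi_i\|_\infty\le2^{-i}\tau_i,\qquad\|\psi_i\|_\infty\|\nabla\theta_i\|_\infty\le2^{-i-2}\inf\rho_{i-1},$$
and we set $F_i=F_{i-1}+\theta_i\psi_i$. We have
\begin{equation}\label{incr}
|\nabla F_i-\nabla F_{i-1}|\le\rho_{i-1}\big(\tfrac12|\nabla\psi_i|+2^{-i-2}\big)\le\tfrac58\rho_{i-1}.
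\end{equation}
Hence $\rho_i>0$ and the induction continues. The functions $F_i$ converge uniformly to a $1$-Lipschitz function $f$, and $\|f-F_i\|_\infty\le2^{-i}\tau_{i+1}$.

For $\mu$-a.e.\ $x$ we have $\sum_i|\nabla\psi_i(x)|<\infty$. At such a point, \eqref{incr} shows that $\nabla F_i(x)$ converges to some $\xi$, and that
$$\inf_i\rho_i(x)\ge\prod_i\big(1-\tfrac12|\nabla\psi_i(x)|-2^{-i-2}\big)>0 .$$
So $\theta_i(x)$ converges to a number $\theta(x)>0$. Fix $v$ and put $\ell=\langle\xi,\pi v\rangle$. We write $f=F_{i-1}+\theta_i\psi_i+(f-F_i)$ and use \eqref{taylor} for $F_{i-1}$. As $i\to\infty$ we obtain
$$\Delta_tf(x,v)=\ell+\theta(x)\,\Delta_t\psi_i(x,v)+o(1),\qquad\text{uniformly for }\tau_{i+1}\le t\le\tau_i .$$
For $t\ge\tau_i$ we have $|\Delta_t\psi_i(x,v)|\le2^{1-i}$. For $t\le\tau_{i+1}$, \eqref{taylor} gives
$$|\Delta_t\psi_i(x,v)|\le|\nabla\psi_i(x)|\,\|v\|+2^{-i-1}\|v\|^2=o(1).$$
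It follows that $\Delta_{\tau_i}f(x,v)\to\ell$, and that
$$\limsup_{t\downarrow0}|\Delta_tf(x,v)-\ell|\ge\theta(x)\limsup_iM\psi_i(x,v).$$
These two facts give the claim.
\end{proof}

In the opposite direction, every Lipschitz function produces a null sequence. If $f$ is $1$-Lipschitz and $\xi$ is a $\mu$-gradient of $f$, we set
$$e_f(x,v)=\limsup_{t\downarrow0}|\Delta_tf(x,v)-\langle\xi(x),\pi v\rangle|.$$
Note that $\omega_f\le2e_f$.

\begin{lemma}\label{extract}
There is a null sequence such that $\liminf_nM\varphi_n(x,v)\ge\frac13e_f(x,v)$ for $\mu$-a.e.\ $x$ and all $v$.
\end{lemma}

\begin{proof}
Let $f_n$ be as in \eqref{approx}. Letting $t\downarrow0$ we see that
$$M(f-f_n)(x,v)\ge e_f(x,v)-|\nabla f_n(x)-\xi(x)|\,\|v\| .$$
For fixed $n$ we have $\liminf_mM(f_m-f_n)\ge M(f-f_n)$ pointwise. We can therefore choose $m(n)\ge n$ such that
$$M(f_{m(n)}-f_n)(x,v)\ge M(f-f_n)(x,v)-1/n$$
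for the first $n$ elements $v$ of $\Gamma$ and all $x$ outside a set of measure $2^{-n}$. Let $0\le\chi_n\le1$ be smooth, equal to $1$ on $B(0,n)$, supported in $B(0,n+2)$, with $|\nabla\chi_n|\le1$. Then $\varphi_n=\frac13\chi_n(f_{m(n)}-f_n)$ is a null sequence. The Borel--Cantelli lemma gives the inequality.
\end{proof}

\subsection{Existence and structure of the bundle}

For each $v\in\Gamma$, the essential supremum of the functions $\omega_f(\cdot,v)$ over all $1$-Lipschitz $f$ is attained by a countable subfamily. We collect these functions in one sequence $(f^j)$ and set $\kappa=\sup_j\omega_{f^j}$. Then every $1$-Lipschitz $f$ satisfies
\begin{equation}\label{kappa}
\omega_f(x,v)\le\kappa(x,v)\qquad\text{for $\mu$-a.e.\ $x$ and all $v$.}
\end{equation}

\begin{definition}
We set $D^+(x)=\{v\in\G:\kappa(x,v)=0\}$ and
$$D(\mu,x)=\{v\in\G\ :\ v\in D^+(x)\text{ and }v^{-1}\in D^+(x)\}.$$
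\end{definition}

These sets are closed and invariant under $\delta_t$ for $t>0$, and their graphs are Borel. By \eqref{kappa} they do not depend on the choice of $(f^j)$, up to a null set of points $x$.

\begin{prop}\label{basic}
In each of the following statements the exceptional null set of points $x$ is independent of $v$.
\begin{enumerate}
\item Every null sequence has a subsequence along which $M\varphi_n(x,v)\to0$ for a.e.\ $x$ and all $v\in D^+(x)$.
\item If $f$ is $1$-Lipschitz, then $e_f(x,v)=0$ for a.e.\ $x$ and all $v\in D^+(x)$, whichever $\mu$-gradient is used.
\item If $K$ is compact, then $\dist(x\,\delta_tv,K)=o(t)$ as $t\downarrow0$ for a.e.\ $x\in K$ and all $v\in D^+(x)$.
\item There is a $1$-Lipschitz function $f_\mu$ such that $\omega_{f_\mu}(x,v)>0$ for a.e.\ $x$ and all $v\notin D^+(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Lemma \ref{glue} with the same sequence for all $i$, and use \eqref{kappa}. Statement (2) follows from (1) and Lemma \ref{extract}. Statement (3) is (2) for $f=\dist(\cdot,K)$. For (4), take the null sequences that Lemma \ref{extract} associates with the functions $f^j$. Apply Lemma \ref{glue} to a list in which each of them occurs infinitely often. The resulting function satisfies $\omega_{f_\mu}\ge\frac13\theta\sup_je_{f^j}\ge\frac16\theta\kappa$.
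\end{proof}

We fix $f_\mu$ and a $\mu$-gradient $\xi$ of it. A \emph{blow-up} at $x$ along a sequence $t_k\downarrow0$ is a locally uniform limit
$$g(z)=\lim_k\Delta_{t_k}f_\mu(x,z)-\langle\xi(x),\pi z\rangle .$$
It is a $2$-Lipschitz function on $\G$ with $g(0)=0$. Every sequence $t_k\downarrow0$ has a subsequence along which a blow-up exists. By (2) and (4), for a.e.\ $x$,
\begin{equation}\label{blow}
v\in D^+(x)\iff g(v)=0\text{ for every blow-up $g$ at $x$.}
\end{equation}

\begin{lemma}\label{invariant}
Almost all of $\G$ is covered by countably many compact sets $K$ with the following property. Let $g$ be a blow-up at a point $x\in K$ along $(t_k)$, and suppose that $\dist(x\,\delta_{t_k}z,K)=o(t_k)$. Then $g(zw)=g(z)$ for all $w\in D^+(x)$.
\end{lemma}

\begin{proof}
Write $f=f_\mu$. By the theorems of Lusin and Egorov, there are compact sets $K$ of measure arbitrarily close to $1$ such that:
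\begin{itemize}
\item $e_f(x,\cdot)=0$ on $D^+(x)$ for every $x\in K$;
\item $\xi$ and the functions $e_f(\cdot,w)$, $w\in\Gamma$, are continuous on $K$;
\item for each $w\in\Gamma$, $\sup_{t\le r}|\Delta_tf(y,w)-\langle\xi(y),\pi w\rangle|$ converges to $e_f(y,w)$ uniformly in $y\in K$ as $r\downarrow0$.
\end{itemize}
For $x\in K$ and $w\in\Gamma$ we deduce
$$\limsup_{K\ni y\to x,\ t\downarrow0}|\Delta_tf(y,w)-\langle\xi(x),\pi w\rangle|\le e_f(x,w).$$
Both sides are Lipschitz in $w$, so this holds for all $w\in\G$.

Now choose $y_k\in K$ with $d(y_k,x\,\delta_{t_k}z)=o(t_k)$. Conjugation by $w$ is continuous and $d$ is homogeneous, so $d(y_k\delta_{t_k}w,x\,\delta_{t_k}(zw))=o(t_k)$. For $w\in D^+(x)$ we conclude that
$$\Delta_{t_k}f(x,zw)-\Delta_{t_k}f(x,z)=\Delta_{t_k}f(y_k,w)+o(1)\to\langle\xi(x),\pi w\rangle .\qedhere$$
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{main}
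Let $\mu$ be a Radon measure on a Carnot group $\G$. Then $D(\mu,x)$ is a homogeneous subgroup for $\mu$-a.e.\ $x$, and the following hold.
\begin{enumerate}
\item If $f:\G\to\R$ is Lipschitz, then for $\mu$-a.e.\ $x$ there is $\xi(x)\in\g_1$ such that
$$f(xv)=f(x)+\langle\xi(x),\pi v\rangle+o(\|v\|)\qquad\text{as }v\to0,\ v\in D(\mu,x).$$
\item For $\mu$-a.e.\ $x$, the derivative $\partial_vf_\mu(x)$ exists for no $v\notin D(\mu,x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be as in Lemma \ref{invariant}. For a.e.\ $x\in K$ and all $z,w\in D^+(x)$, Proposition \ref{basic}(3) and that lemma give $g(zw)=g(z)=0$ for every blow-up $g$ at $x$. By \eqref{blow}, $zw\in D^+(x)$. Thus $D^+(x)$ is a semigroup, and $D(\mu,x)$ is a homogeneous subgroup.

Statement (1) follows from Proposition \ref{basic}(2). Indeed, the functions $\Delta_tf(x,\cdot)$ are equi-Lipschitz, so their convergence is uniform on the unit sphere of $D(\mu,x)$. If $v\notin D(\mu,x)$, then $v$ or $v^{-1}$ lies outside $D^+(x)$. By Proposition \ref{basic}(4), one of the two one-sided limits in \eqref{der} does not exist. This proves (2).
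\end{proof}

\subsection{A transport formulation}

The bundle can be described without reference to Lipschitz functions. Let $\mu$ be a probability measure and let $v:\G\to\G$ be a bounded Borel field. We denote by $\mathcal T_v$ the set of the measures $T$ given by
$$\langle T,\varphi\rangle=\int h(x)\,\Delta_{t(x)}\varphi(x,v(x))\,d\mu(x),$$
where $h$ and $t$ are Borel functions with $|h|\le1$, $t\le1$ and $\inf t>0$. These are superpositions of dipoles in the direction $v$, with arbitrary signs and lengths. The next result says that $v$ lies in $D^+$ exactly when such dipoles can be connected, up to controlled errors, by horizontal flows with bounded density with respect to $\mu$. Its proof uses an estimate of the type that describes the completion of measures in the Kantorovich norm \cite{BCJ}, \cite[Proposition 2.3]{BBD}.

\begin{prop}\label{transport}
We have $v(x)\in D^+(x)$ for $\mu$-a.e.\ $x$ if and only if for every $\eps>0$ there is $C_\eps$ such that each $T\in\mathcal T_v$ can be written as
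$$T=\nu-\div(\sigma\mu+\lambda),\qquad\|\nu\|\le C_\eps,\quad\|\sigma\|_{L^\infty(\mu)}\le C_\eps,\quad\|\lambda\|\le\eps,$$
with a scalar measure $\nu$, a $\g_1$-valued field $\sigma$ and a $\g_1$-valued measure $\lambda$.
\end{prop}

\begin{proof}
Put $I(\varphi)=\int M\varphi(x,v(x))\,d\mu=\sup_{T\in\mathcal T_v}\langle T,\varphi\rangle$. If $v\in D^+$ a.e., then $I(\varphi_n)\to0$ for all null sequences, by Proposition \ref{basic}(1) and bounded convergence. The converse follows from Lemma \ref{extract} applied to $f_\mu$, Fatou's lemma and Proposition \ref{basic}(4).

This property of null sequences holds if and only if for every $\eps$ there is $C_\eps$ such that
\begin{equation}\label{epsC}
I(\varphi)\le C_\eps\|\varphi\|_\infty+C_\eps\int|\nabla\varphi|\,d\mu+\eps\|\nabla\varphi\|_\infty\qquad\forall\varphi\in C_c^\infty(\G).
\end{equation}
One implication is clear. For the other, suppose that $\varphi_n$ violates \eqref{epsC} with $C_\eps=n$, and normalize $\|\nabla\varphi_n\|_\infty=1$. Since $I(\varphi_n)\le\sup\|v\|$, the $\varphi_n$ form a null sequence, and $I(\varphi_n)\ge\eps$.

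Finally, we apply the Hahn--Banach theorem to the triples $(\varphi,\nabla\varphi,\nabla\varphi)$ in $C_0(\G)\times L^1(\mu;\g_1)\times C_0(\G;\g_1)$. It shows that $T$ is dominated by the right-hand side of \eqref{epsC} if and only if $T$ has the stated form.
\end{proof}

\section{Comparison with the decomposability bundle}\label{s4}

To bound $D$ from above we need two lemmas. The first says that, in the definition of a null sequence, only the tangential part of the gradient matters.

\begin{lemma}\label{tangential}
Let $u_k\in C_c^\infty(\G)$ be equi-Lipschitz, with $\|u_k\|_\infty\to0$ and $\int|P_x\nabla u_k|\,d\mu\to0$. Let $0<\tau_k\le1$, and let $v(x)\in D^+(x)$ be a Borel field. Then
$$\sup_{\tau_k\le t\le1}|\Delta_tu_k(x,v(x))|\to0\qquad\text{in $\mu$-measure.}$$
\end{lemma}

\begin{proof}
We may assume $|\nabla u_k|\le\frac12$. Lemma \ref{normal} gives $\eta_k\in C_c^\infty(\G)$ with $|\eta_k|\le\tau_k/k$, $|\nabla\eta_k|\le\frac12$ and $\int|\nabla\eta_k-(\nabla u_k-P_x\nabla u_k)|\,d\mu\le1/k$. Then $u_k-\eta_k$ is a null sequence. By Proposition \ref{basic}(1), applied to each subsequence, $M(u_k-\eta_k)(x,v(x))\to0$ in measure. It remains to note that $|\Delta_t\eta_k|\le2/k$ for $t\ge\tau_k$.
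\end{proof}

The second lemma provides the test functions. It uses a random subset of a net, a familiar device in the theory of metric embeddings.

\begin{lemma}\label{test}
Let $N\subset W$ be homogeneous subgroups, with $N$ normal in $W$, and let $a>0$. There is a random smooth function $\Phi:\G\to[0,1]$ such that:
\begin{enumerate}
\item $\|\nabla\Phi\|_\infty+\Lip(\nabla\Phi)\le C$;
\item $\nabla\Phi(z)$ is orthogonal to $N\cap\g_1$ for every $z\in W$;
\item if $z,v\in W$ and $\dist(v,N)\ge a$, then $\Phi(z)=1$ and $\Phi(zv)=0$ with probability at least $p$.
\end{enumerate}
The constants $C$ and $p>0$ depend only on $\G$ and $a$.
\end{lemma}

\begin{proof}
Put $r=a/5$. Since $N$ acts on $\G$ by isometries, $\varrho(z,z')=\dist(Nz,z')$ is a pseudo-distance. Let $\{a_i\}$ be a maximal $r$-separated subset of $(W,\varrho)$. For any $z$, the points $a_i$ with $\varrho(a_i,z)<3r$ have left $N$-translates in $B(z,3r)$, and these translates are $r$-separated for $d$. Their number is therefore at most a constant $m=m(\G)$.

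We keep each $a_i$ with probability $\frac12$, independently. Let $A$ be the union of the sets $\{\varrho(a_i,\cdot)<2r\}$ over the points that are kept. We define
$$\Phi(z)=\int_Ak(y^{-1}z)\,dy,$$
where $k$ is a fixed smooth probability density supported in $B(0,r)$. Left-invariant derivatives of $\Phi$ fall on $k$, which gives (1). Since $NA=A$, the function $\Phi$ is constant on each coset $Nz$. For $z\in W$ we have $Nz=zN$, which gives (2).

Let $z,v$ be as in (3). Then $\varrho(z,zv)=\dist(zN,zv)\ge5r$. Choose $i$ with $\varrho(a_i,z)<r$. At most $m$ indices $j$ satisfy $\varrho(a_j,zv)<3r$, and $i$ is not among them. With probability at least $2^{-m-1}$, the point $a_i$ is kept and all these $a_j$ are discarded. In that event $B(z,r)\subset A$ and $B(zv,r)\cap A=\emptyset$, so that $\Phi(z)=1$ and $\Phi(zv)=0$.
\end{proof}

\begin{theorem}\label{upper}
Let $\mu$ be a Radon measure concentrated on a homogeneous subgroup $W$ of $\G$ (for instance $W=\G$). For $\mu$-a.e.\ $x$ we have $V(\mu,x)\subset W$ and
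$$V(\mu,x)\subset D(\mu,x)\subset D^+(x)\subset N_W(x),$$
where $N_W(x)$ is the smallest normal subgroup of $W$ containing $V(\mu,x)$. In particular $D(\mu,x)\cap\g_1=V(\mu,x)\cap\g_1$.
\end{theorem}

\begin{proof}
The first inclusion follows from \cite[Theorem 1.2]{DMMPR} and Theorem \ref{main}(2), but here is a direct argument. If a curve $\gamma$ has a velocity at $\tau$ and $f_\mu\circ\gamma$ is differentiable at $\tau$, then $\partial_{\gamma'(\tau)}f_\mu(\gamma(\tau))$ exists. By Theorem \ref{main}(2), $\gamma'(\tau)\in D(\mu,\gamma(\tau))$ unless $\gamma(\tau)$ lies in a fixed $\mu$-null set. So the subspaces $D(\mu,x)\cap\g_1$ have the property in Definition \ref{dec}, and therefore contain $H(x)$. Since $D(\mu,x)$ is a group, it contains $V(\mu,x)$.

For $x\in W$ we have $\dist(x\,\delta_tv,W)=t\dist(v,W)$. Proposition \ref{basic}(3), for compact sets $K\subset W$, thus gives $D^+(x)\subset W$ a.e. The group $N_W(x)$ corresponds to the ideal generated by $H(x)$ in the Lie algebra of $W$. It is homogeneous, it depends on $x$ in a Borel way, and its first layer is $H(x)$.

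Suppose that $D^+(x)\not\subset N_W(x)$ on a set of positive measure. By measurable selection and Lusin's theorem, we find $a>0$, a compact set $K\subset W$ with $\mu(K)>0$, and a continuous field $v$ on $K$ such that $H$ and $N_W$ are continuous on $K$ and
$$v(x)\in D^+(x),\qquad\|v(x)\|\le1,\qquad\dist(v(x),N_W(x))\ge2a\qquad\forall x\in K.$$
We put $v=0$ outside $K$.

Given $\eps>0$, choose disjoint compact sets $K_1,\dots,K_l\subset K$ of total measure at least $\mu(K)/2$, and points $x_j\in K_j$. We take the sets so small that
$$\|P_x-P_{x_j}\|\le\eps,\qquad\dist(v(x),N_W(x_j))\ge a\qquad\forall x\in K_j.$$
Choose cut-off functions $0\le\chi_j\le1$ with disjoint compact supports, such that $\chi_j=1$ near $K_j$ and $\mu(\spt\chi_j\setminus K_j)\le\eps/l$. Let $\Phi_j$ be given by Lemma \ref{test} for $N=N_W(x_j)$, and set
$$u(x)=\sum_jt\,\chi_j(x)\,\Phi_j(\delta_{1/t}x).$$
If $t\le\eps$ is small enough, then $|u|\le\eps$, $|\nabla u|\le C+1$, and $\chi_j=1$ on the $t$-neighbourhood of $K_j$. At $x\in K_j$ the vector $\nabla u(x)$ is orthogonal to $H(x_j)$, because $\delta_{1/t}x\in W$. Hence
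$$\int|P_x\nabla u|\,d\mu\le(2C+1)\eps .$$
On the other hand, for $x\in K_j$,
$$\Delta_tu(x,v(x))=\Phi_j\big((\delta_{1/t}x)\,v(x)\big)-\Phi_j(\delta_{1/t}x).$$
By Lemma \ref{test}(3) and Fubini's theorem, the $\Phi_j$ can be chosen so that this quantity equals $-1$ on a set of measure at least $p\,\mu(K)/2$. Since $C$ and $p$ do not depend on $\eps$, letting $\eps\to0$ contradicts Lemma \ref{tangential}.
\end{proof}

When $\G$ is abelian all subgroups are normal. Theorems \ref{main} and \ref{upper} then reduce to the theorem of Alberti and Marchese.

\section{The bundle of a doubling measure}\label{s5}

\subsection{Doubling measures on homogeneous subgroups}

The additional directions come from the following lemma, which is a form of the Mautner phenomenon (see \cite{Moore}).

\begin{lemma}\label{mautner}
Let $W$ be a homogeneous subgroup with Lie algebra $\mathfrak w$, and let $g:W\to\R$ be Lipschitz for $d$. Then
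$$\mathfrak z=\{X\in\mathfrak w\ :\ g(z\exp(hX))=g(z)\ \ \forall z\in W,\ h\in\R\}$$
is an ideal of $\mathfrak w$.
\end{lemma}

\begin{proof}
The set $\mathfrak z$ is the Lie algebra of the closed group of right periods of $g$. Suppose that its normalizer $\mathfrak n$ is not all of $\mathfrak w$. Since $\mathfrak w$ is nilpotent, there is $Y\in\mathfrak w\setminus\mathfrak n$ with $[Y,\mathfrak n]\subset\mathfrak n$. Choose $X\in\mathfrak z$ with $U=[X,Y]\notin\mathfrak z$. For $h\in\R$ and $\eps\to0$ consider
$$c_\eps=\exp(-\eps Y)\exp(hX/\eps)\exp(\eps Y)=\exp\big(hX/\eps+hU+O(\eps)\big).$$
All the terms in the last exponent lie in $\mathfrak n$, and $\exp\mathfrak z$ is normal in $\exp\mathfrak n$. Hence $c_\eps\in\exp(hU+O(\eps))\exp\mathfrak z$, and $g(zc_\eps)\to g(z\exp(hU))$.

We may also remove the three factors of $c_\eps$ one at a time, starting from the right. This gives $|g(zc_\eps)-g(z)|\le2\Lip(g)\|\exp(\eps Y)\|\to0$. So $U\in\mathfrak z$, a contradiction.
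\end{proof}

\begin{theorem}\label{doubling}
Let $W$ be a homogeneous subgroup of $\G$, and let $\mu$ be a doubling measure on $(W,d)$. Then $D(\mu,x)=N_W(x)$ for $\mu$-a.e.\ $x$.
\end{theorem}

\begin{proof}
Let $K$ be as in Lemma \ref{invariant}. Almost every $x\in K$ is a density point of $K$. At such a point the doubling property gives $\dist(x\,\delta_tz,K)=o(t)$ for every $z\in W$. Hence every blow-up $g$ at $x$ satisfies $g(zw)=g(z)$ for $z\in W$ and $w\in V(\mu,x)$. By Lemma \ref{mautner} the same is true for $w\in N_W(x)$, so $g$ vanishes on $N_W(x)$. By \eqref{blow} this group is contained in $D^+(x)$, and hence in $D(\mu,x)$. The opposite inclusion is Theorem \ref{upper}.
\end{proof}

Suppose that $\mu$ is invariant under right translation by $\exp(\R w)$, with $w\in\g_1$. Then $w\in H(x)$ a.e., by Lemma \ref{smirnov} applied to $S=\chi w\mu$ with $\chi\in C_c^\infty(\G)$. In particular, the Haar measure of a homogeneous subgroup $W$ has $H(x)=W\cap\g_1$.

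\begin{corollary}\label{sharp}
Let $V_0$ be the subgroup generated by a linear subspace $H_0\subset\g_1$. There are measures $\mu_1$ and $\mu_2$, both with decomposability bundle $V_0$, such that $D(\mu_1,\cdot)=V_0$ and $D(\mu_2,\cdot)$ is the normal closure of $V_0$ in $\G$. Consequently, the decomposability bundle is maximal for all Radon measures on $\G$ if and only if $\G$ is abelian.
\end{corollary}

\begin{proof}
We take for $\mu_1$ the Haar measure of $V_0$ and apply Theorem \ref{upper} with $W=V_0$.

Let $\vartheta$ be a doubling measure on $\R$ carried by a Borel set $E$ of Lebesgue measure zero \cite{BA}. Choose linear coordinates $y_i$ on the orthogonal complement of $H_0$ in $\g_1$. Let $m$ be the product of the Lebesgue measure on $H_0$ with one copy of $\vartheta$ for each $y_i$. Let $\mu_2$ be the product of $m$ with the Lebesgue measure on $\g_2\oplus\dots\oplus\g_s$.

Left and right translations map the fibres of $\pi$ to one another and preserve their Lebesgue measure. So the slice of $B(x,r)$ over $y\in\g_1$ has measure $r^q\beta((y-\pi x)/r)$, where $q=\sum_{i\ge2}i\dim\g_i$. The function $\beta$ is bounded, has bounded support, and is bounded below near $0$. Since $m$ is doubling, so is $\mu_2$.

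The measure $\mu_2$ is invariant under right translation by $\exp(H_0)$, so $H_0\subset H(x)$. It is carried by the set where all the $y_i$ belong to $E$. For every Lipschitz curve we have $(y_i\circ\gamma)'=0$ a.e.\ on $\{y_i\circ\gamma\in E\}$. By minimality, $H(x)=H_0$. Theorem \ref{doubling} with $W=\G$ now gives $D(\mu_2,\cdot)$.

If $\G$ is not abelian, we choose $H_0=\R X$ with $X\in\g_1$ not central. Then $V_0$ is not normal.
\end{proof}

\begin{example}
Maximality can fail even for the surface measure of a vertical hyperplane. In the Engel group, with $[X_1,X_2]=X_3$ and $[X_1,X_3]=X_4$, let $\mu$ be the Haar measure of $W=\operatorname{span}(X_1,X_3,X_4)$. Then $V(\mu,x)=\operatorname{span}(X_1)$, and Theorem \ref{doubling} gives $D(\mu,x)=\operatorname{span}(X_1,X_4)$. This lies strictly between $V(\mu,x)$ and its normal closure in $\G$, which is $W$.
\end{example}

\subsection{The Heisenberg groups}

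Let now $\G$ be a Heisenberg group, with centre $Z=\g_2$. If $V(\mu,x)$ is trivial or contains $Z$, it is normal, and $D(\mu,x)=V(\mu,x)$. Otherwise $V(\mu,x)$ is a non-trivial abelian subgroup contained in $\g_1$; we then call $x$ \emph{isotropic}. At a.e.\ isotropic point, Theorem \ref{upper} leaves two possibilities for $D(\mu,x)$, namely $V(\mu,x)$ and $V(\mu,x)Z$. We denote by $C(x)$ the centralizer of $V(\mu,x)$.

The measure $\mu$ is \emph{asymptotically doubling} if
$$\limsup_{r\downarrow0}\frac{\mu(B(x,2r))}{\mu(B(x,r))}<\infty\qquad\text{for $\mu$-a.e.\ }x.$$
The Vitali covering theorem and the density theorem hold for such measures \cite[Section 3.4]{HKST}. Put $T_{x,r}(y)=\delta_{1/r}(x^{-1}y)$. A \emph{tangent measure} at $x$ is a weak* limit of the measures $\mu(B(x,r_k))^{-1}(T_{x,r_k})_\sharp\mu$ with $r_k\downarrow0$. At a.e.\ $x$, every sequence $r_k\downarrow0$ has a subsequence that yields a tangent measure. Moreover, every dilate of a tangent measure is a positive multiple of a tangent measure.

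\begin{theorem}\label{heis}
Let $\mu$ be an asymptotically doubling Radon measure on a Heisenberg group. For $\mu$-a.e.\ isotropic $x$, we have $D(\mu,x)=V(\mu,x)Z$ if every tangent measure $\nu$ at $x$ satisfies
$$\text{\rm(a)}\quad Z\subset\spt\nu,\qquad\qquad\text{\rm(b)}\quad\nu\big(B(0,1)\setminus C(x)\big)>0,$$
and $D(\mu,x)=V(\mu,x)$ otherwise.
\end{theorem}

\begin{proof}
\emph{The conditions are sufficient.} Let $K$ be as in Lemma \ref{invariant}, and let $x$ be a typical density point of $K$ at which (a) and (b) hold. Let $g$ be a blow-up at $x$ along $(t_k)$. After passing to a subsequence, $(t_k)$ also yields a tangent measure $\nu$. For $z\in\spt\nu$ we have $\dist(x\,\delta_{t_k}z,K)=o(t_k)$, because $x$ is a density point. Hence
$$g(zw)=g(z)\qquad\forall z\in\spt\nu,\ w\in V(\mu,x).$$
Condition (b), applied to the dilates of $\nu$, gives points $s_j\in\spt\nu\setminus C(x)$ with $s_j\to0$. Fix $c\in Z$. Since $s_j$ does not commute with $V(\mu,x)$, there is $w_j\in V(\mu,x)$ with $s_jw_j=c\,w_js_j$. By (a) we have $c\in\spt\nu$, and so
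$$g(s_j)=g(s_jw_j)=g(c\,w_js_j)=g(c\,w_j)+O(\|s_j\|)=g(c)+O(\|s_j\|).$$
Thus $g(c)=0$, and $Z\subset D(\mu,x)$ by \eqref{blow}.

\emph{Condition {\rm(a)} is necessary.} Almost all of $\G$ is covered by countably many compact sets $K$ such that, for some $\Lambda$,
\begin{equation}\label{unif}
\mu(B(y,2r))\le\Lambda\,\mu(B(y,r))\qquad\forall y\in K,\ r<1/\Lambda.
\end{equation}
Let $x\in K$ be a typical point with $Z\subset D(\mu,x)$. Let $c\in Z$, and let $\nu$ be a tangent measure along $(r_k)$. Proposition \ref{basic}(3) gives $y_k\in K$ with $T_{x,r_k}(y_k)\to c$. By \eqref{unif}, for each $\eps>0$ the ratio $\mu(B(y_k,\eps r_k))/\mu(B(x,r_k))$ stays bounded below. So $c\in\spt\nu$.

\emph{Condition {\rm(b)} is necessary.} If (b) fails at $x$, then for every $\eps>0$ there are arbitrarily small $r$ with
\begin{equation}\label{flat}
\mu\big(\{y\in B(x,r):\dist(y,x\,C(x))\ge\eps^2r\}\big)\le\eps\,\mu(B(x,r)).
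\end{equation}
The isotropic points that have this property and satisfy $Z\subset D(\mu,x)$ form a $\mu$-measurable set. Suppose that it is not null. It then contains a compact set $K$ with $\mu(K)>0$ on which $H$ is continuous and \eqref{unif} holds. Fix $c\in Z$ with $\|c\|=1$, and put $a=\dist(c,\g_1)>0$.

Let $\eps$ be small. By the Vitali and density theorems there are finitely many disjoint balls $B_j=B(x_j,r_j)$, with $x_j\in K$, $r_j\le\eps$ and $\sum_j\mu(B_j)\ge\mu(K)/2$, which satisfy \eqref{flat} and
$$\mu(B_j\setminus K)\le\eps\mu(B_j),\qquad\|P_y-P_{x_j}\|\le\eps\quad\forall y\in K\cap B_j.$$
Put $t_j=\eps r_j$. Let $\Phi_j$ be given by Lemma \ref{test} for $W=C(x_j)$ and $N=V(\mu,x_j)$. Let $0\le\chi_j\le1$ be smooth, supported in $B_j$, equal to $1$ on $B(x_j,\frac34r_j)$, with $|\nabla\chi_j|\le5/r_j$. The function
$$u=\sum_jt_j\,\chi_j\cdot(\Phi_j\circ T_{x_j,t_j})$$
satisfies $|u|\le\eps$ and $|\nabla u|\le C+5\eps$.

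Call $y\in B_j$ \emph{good} if $y\in K$ and $T_{x_j,t_j}(y)=ze$ with $z\in C(x_j)$ and $\|e\|\le\eps$. The other points of $B_j$ have measure at most $2\eps\mu(B_j)$. At a good point, Lemma \ref{test}(1) and (2) give $|P_y\nabla u(y)|=O(\eps)$. Therefore $\int|P_y\nabla u|\,d\mu=O(\eps)$.

If $y$ is good and lies in $B(x_j,r_j/2)$, then, since $c$ is central,
$$\Delta_{t_j}u(y,c)=\Phi_j(zce)-\Phi_j(ze)=\Phi_j(zc)-\Phi_j(z)+O(\eps).$$
By \eqref{unif}, these points have measure at least $(\Lambda^{-1}-2\eps)\mu(B_j)$. By Lemma \ref{test}(3) and Fubini's theorem, the $\Phi_j$ can be chosen so that $\max_j|\Delta_{t_j}u(y,c)|\ge\frac12$ on a subset of $K$ of measure at least $p\,\mu(K)/(4\Lambda)$. Letting $\eps\to0$ contradicts Lemma \ref{tangential}, applied with $v=c$ on $K$ and $v=0$ elsewhere.
\end{proof}

\end{document}
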